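\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\cD}{\overline{\Delta}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Distributions, thin singularities and the h-principle on Stein manifolds}
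\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the existence of holomorphic distributions with prescribed non-integrability on Stein manifolds. More generally, we look for holomorphic tensor fields whose jets avoid a set $\Sigma$ defined independently of the coordinates. We show that, if $\Sigma$ is algebraic of codimension at least two, the only obstruction is topological and Runge approximation holds. The manifold is neither shrunk nor deformed. This is a holomorphic counterpart of Gromov's theorem on open invariant relations, and it contains the immersion theorem of Eliashberg and Gromov and the submersion theorem of Forstneri\v c. It gives the h-principle for distributions of maximal growth, of any rank and outside a sparse set of dimensions. In particular, we characterize by their Chern classes the Stein fourfolds that carry a holomorphic Engel structure. We also determine the Stein manifolds $X$ such that $X\times\C$ carries a contact structure with separated variables $dz=\omega$.
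\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold of dimension $n$ and let $\D\subset TX$ be a holomorphic subbundle of rank $k$, $2\le k<n$. Denote by $\D^j(x)$ the span of the values at $x$ of the brackets of length at most $j$ of local sections of $\D$. If $n_j$ is the dimension of the free nilpotent Lie algebra of step $j$ on $k$ generators, we have
$$\dim \D^j(x)\le \min\{n_j,n\}.$$
The distribution has \emph{maximal growth} if equality holds for all $j$ and all $x$; it is then completely non-integrable. For $k=2$ and $n=4$ these are the \emph{Engel structures}, an example being
\begin{equation}\label{engel}
dz_1=x_1\,dx_2,\qquad dz_2=x_1^2\,dx_2 .
\end{equation}
Systems of the form $dz=\omega(x)$, such as this one, are said to have \emph{separated variables}. Falla Luza and Rosas \cite{FR} determined their first integrals and, in the completely non-integrable case, constructed tangent vector fields with dense leaves. Here we consider a question that comes before any global theory of this kind: which manifolds carry distributions of a given non-integrability type? On a Stein manifold, a generic distribution has maximal growth only outside an analytic subset, and small perturbations do not remove this subset. We remove it by a method that does not depend on the particular structure, so we first describe the general setting.

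Fix a rational representation $\mu\colon\gl(n,\C)\to\gl(V)$ and an integer $r\ge0$. A holomorphic map $f$ from an open set of $\C^n$ to $V$ is regarded as a tensor field. Its pullback by a locally biholomorphic map $\Psi$ is
$$\Psi^*f=\mu(d\Psi)^{-1}\,(f\circ\Psi).$$
Let $J$ be the space of polynomial maps $\C^n\to V$ of degree at most $r$, with a fixed norm, and let $jf(z)\in J$ be the Taylor polynomial of $f(z+\cdot)$. Then
$$j(\Psi^*f)(z)=T_\Psi(z)\, jf(\Psi(z)),$$
where $T_\Psi(z)\in\gl(J)$ depends only on the derivatives of $\Psi$ at $z$ of orders $1,\dots,r+1$. A closed set $\Sigma\subset J$ is \emph{invariant} if it is preserved by all the maps $T_\Psi(z)$.

On a manifold $X$, the representation $\mu$ defines a tensor bundle $\E=V_X$, and an invariant set defines a closed subset $\Sigma(\E)$ of the bundle $J^r\E$ of holomorphic $r$-jets. We also allow $\E=V_X\otimes E$, where $E$ is a holomorphic vector bundle of rank $e$. In this case $V$ is replaced by $V\otimes\C^e$ in all local statements, and $\Sigma$ must also be invariant under holomorphic changes of frame of $E$.

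\begin{defn}
A \emph{formal solution} is a continuous section of $J^r\E\setminus\Sigma(\E)$. A \emph{solution} is a holomorphic section $f$ of $\E$ such that $jf$ is a formal solution. We say that the \emph{h-principle with approximation} holds for $\Sigma$ if the following is true on every Stein manifold $X$ of dimension $n$. Let $K\subset X$ be a compact $\mathcal O(X)$-convex set, possibly empty, and let $\sigma$ be a formal solution on $X$ that equals $jf$ near $K$ for some solution $f$. Then there are solutions $F$ on $X$, arbitrarily close to $f$ on $K$, such that $jF$ is homotopic to $\sigma$ through formal solutions.
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
The h-principle with approximation holds for every invariant algebraic set $\Sigma\subset J$ of codimension at least two.
\end{thm}

There is no restriction on the order $r$, and $\Sigma$ need not be thin in the directions of the highest derivatives. The statement is false in codimension one; see Example \ref{picard}.

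Let us return to distributions. Let $s$ be the least integer with $n_s\ge n$. A \emph{formal distribution of maximal growth} is a continuous choice, for each $x\in X$, of the $(s-1)$-jet at $x$ of a germ of distribution of maximal growth.

\begin{thm}\label{growth}
Let $2\le k<n$ and suppose that $n$ is none of the numbers $n_j$. On a Stein manifold of dimension $n$, every formal distribution of rank $k$ and maximal growth is homotopic to the jet of a holomorphic distribution of maximal growth.
\end{thm}

For $k=2$ the excluded dimensions are $3,5,8,14,23,\dots$, and for $k=3$ they are $6,14,32,\dots$. The formal condition is purely topological. In the first case covered by the theorem it can be made explicit.

\begin{cor}\label{corengel}
A Stein manifold $X$ of dimension four carries a holomorphic Engel structure if and only if there are $w,l\in H^2(X,\Z)$ such that
$$c_1(TX)=3w+4l,\qquad c_2(TX)=3w^2+9wl+5l^2 .$$
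\end{cor}

The proof of Theorem \ref{main} reduces the h-principle to a property of germs, and this reduction is valid in any codimension. Write $\Delta_\delta=\{t\in\C\colon|t|<\delta\}$ and consider the \emph{tubes} and the \emph{cross}
$$\T_i(\delta)=\{z\in\C^n\colon |z_j|<\delta\text{ for } j\ne i\},\qquad \Cr(\delta)=\T_1(\delta)\cup\dots\cup\T_n(\delta).$$

\begin{defn}\label{stable}
A germ of solution $f$ is \emph{stably extendable} if, in suitable local coordinates centered at its base point, there is $\delta>0$ with the following property. For each $i\in\{1,\dots,n\}$ and each $R>\delta$ there are $\tau>0$ and entire maps $F_N\colon\C^n\to V$ such that $F_N\to f$ uniformly on $\Delta_\delta^n$ and, for all large $N$,
$$\dist(jF_N,\Sigma)\ge\tau\quad\text{on }\T_i(\delta)\cap\Delta_R^n .$$
\end{defn}

\begin{thm}\label{criterion}
Let $\Sigma\subset J$ be a closed invariant set. If every germ of solution is stably extendable, the h-principle with approximation holds for $\Sigma$.
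\end{thm}

The following application is of codimension one.

\begin{cor}\label{corsep}
Let $X$ be a Stein manifold of even dimension. The following conditions are equivalent.
\begin{enumerate}
\item There is a holomorphic $1$-form $\omega$ on $X$ such that $dz=\omega$ is a contact structure on $X\times\C$.
\item $X$ carries a holomorphic symplectic form.
\item $TX$ carries a continuous nondegenerate skew-symmetric complex bilinear form.
\end{enumerate}
\end{cor}

Let us compare these results with earlier work. In the smooth category, Gromov proved the h-principle for every open invariant relation on an open manifold; see \cite{Gromov,EM}. His argument compresses the manifold into a neighborhood of a skeleton, which cannot be done holomorphically. On Stein manifolds the h-principle has been proved for particular relations, notably for immersions into $\C^q$, $q>n$, by Eliashberg and Gromov \cite{EG}, and for submersions to $\C^q$, $q<n$, by Forstneri\v c \cite{F03}. Both are cases of Theorem \ref{main}. The first proof uses that the condition is linear in each component of the map. The second uses that two nearby submersions differ by a change of coordinates. Distributions of maximal growth have in general neither property.

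Forstneri\v c \cite{F20} solved formal contact structures on a Stein subdomain diffeotopic to the given manifold. Giraldo and S\'anchez Arellano \cite{GS} obtained such results near a skeleton for a class of relations that includes Engel and symplectic structures. In our statements the solution is defined on the whole manifold, with its given complex structure. Holomorphic Engel structures on projective manifolds and on $\C^4$ are studied in \cite{PS,CP}, and the smooth existence theorem is due to Vogel \cite{Vogel}.

We take from \cite{F03} the global induction scheme and the splitting lemma for biholomorphic maps. A remark in Section 2 of that paper explains why solutions cannot be patched linearly: Runge approximation gives no lower bound for the distance from the jets to $\Sigma$. We obtain such a bound along thin tubes in Section \ref{tubes}, and Proposition \ref{etale} shows that thin tubes are enough.

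\section{Extending solutions along tubes}\label{tubes}

In this section $\Sigma$ is invariant, algebraic and of codimension at least two. We write $z=(t,\ell)\in\C\times\C^{n-1}$, with the maximum norm for $\ell$. A quantity is $O(N^{-\infty})$ if it decays faster than every power of $N$.

\subsection*{Main ideas}
The Taylor polynomials $f_N$ of a germ $f$ are large away from the origin, and we do not know where their jets lie. We add a term that is negligible for $|t|<c$, dominates $f_N$ for $|t|>c$, and has its own jets far from $\Sigma$. Near $|t|=c$ this term passes from very small to very large, so the jets of the sum sweep out whole complex lines in $J$. This is harmless, because a generic line misses $\Sigma$. The added term is built from a theta function. Its periodicity gives uniform estimates of the kind that Donaldson \cite{Don} obtains with peak sections.

\subsection*{Two algebraic lemmas}
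We use three families of linear automorphisms of $J$.
\begin{itemize}
\item $U(a)$, $a\in\C$, is the multiplication of jets by $e^{at}$. It is polynomial in $a$, and $U(a+b)=U(a)U(b)$.
\item $\Gamma_N=T_\Psi$ for $\Psi(t,\ell)=(Nt,\ell)$.
\item $\Lambda(t)=T_\Psi(0)$ for $\Psi(s,\ell)=(te^s,\ell)$, where $t\ne0$.
\end{itemize}
The maps $\Gamma_N^{\pm1}$ and $\Lambda(t)^{\pm1}$ preserve $\Sigma$. Their entries are Laurent polynomials in $N$ and in $t$, respectively.

\begin{lem}\label{lines}
There is a nonzero polynomial $G$ on $J\times J$ with the following property. If $\K\subset\{G\ne0\}$ is compact and $N$ is large enough, then
$$x+M\,\Gamma_NU(N)v\notin\Sigma\quad\text{for all }(x,v)\in\K,\ M\in\C .$$
\end{lem}

\begin{proof}
The pairs $(x,u)$ such that $x+\C u$ meets $\Sigma$ form the image of $\Sigma\times\C\times J$ under a polynomial map. This image has dimension at most $2\dim J-1$, so a nonzero polynomial $H$ vanishes on it. The expression $H(x,\Gamma_NU(N)v)$ is a nonzero Laurent polynomial in $N$. Let $G(x,v)$ be the coefficient of the highest power of $N$. Then $H(x,\Gamma_NU(N)v)\neq0$ on $\K$ for large $N$.
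\end{proof}

\begin{lem}\label{cone}
There are an algebraic cone $Z\subset J$ of codimension at least two and an integer $C_0$ with the following property. If $\K\subset J\setminus Z$ is compact and $b>0$ is large enough, then
$$M\,U(b)v\notin\Sigma\quad\text{for all }v\in\K,\ |M|\ge b^{C_0}.$$
\end{lem}

\begin{proof}
Let $v_1,\dots,v_d$ be linear coordinates on $J$. The set $S=\{(b,v)\in\C\times J\colon U(b)v\in\Sigma\}$ has dimension at most $d-1$. So, for each $i$, some nonzero polynomial $P_i(b,v)$ that does not involve $v_i$ vanishes on $S$. Take the homogeneous part of $P_i$ of highest degree $m_i$ in $v$, and let $b^{k_i}P_i^0(v)$ be its term of highest degree in $b$. If $C_0$ exceeds the degrees in $b$ of all the $P_i$, then
$$P_i(b,Mv)=M^{m_i}b^{k_i}\big(P_i^0(v)+O(1/b)\big)$$
for bounded $v$ and $|M|\ge b^{C_0}$. Thus $Z=\{P_1^0=\dots=P_d^0=0\}$ has the stated property. A common factor of the $P_i^0$ involves none of the variables, so $Z$ contains no hypersurface.
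\end{proof}

\subsection*{A theta function}
Put $m=r+2$. Let $q_k\colon\C^{n-1}\to V$, $k\in\Z$, be polynomial maps of degree at most $r$ with $q_{k+m}=q_k$, and set
$$W(\zeta,\ell)=\sum_{k\in\Z}e^{k\zeta-k^2/2}q_k(\ell).$$
Then $W$ is entire and $2\pi i$-periodic in $\zeta$, and $W(\zeta+m,\ell)=e^{m\zeta+m^2/2}W(\zeta,\ell)$. Define the normalized jet
$$v(\zeta,\ell)=e^{-a^2/2}\,U(-a)\,jW(\zeta,\ell),\qquad a=\re\zeta .$$
It satisfies
\begin{equation}\label{period}
v(\zeta+2\pi i,\ell)=v(\zeta,\ell),\qquad v(\zeta+m,\ell)=e^{im\im\zeta}\,v(\zeta,\ell).
\end{equation}

\begin{lem}\label{theta}
Let $G_0$ be a nonzero polynomial on $J$. For almost every choice of $q_0,\dots,q_{m-1}$, we have $v(\zeta,0)\notin Z$ for all $\zeta\in\C$ and $G_0(v(iy,0))\ne0$ for all $y\in\R$.
\end{lem}

\begin{proof}
The scalar series of the above form are the sections of a line bundle of degree $m$ on the elliptic curve $\C/(m\Z+2\pi i\Z)$. By the Riemann--Roch theorem they realize every $r$-jet at every point. Hence the linear map $(q_0,\dots,q_{m-1})\mapsto v(\zeta,0)\in J$ is onto for each $\zeta$. The set $Z$ has real codimension at least four, while $\zeta$ has two real parameters. The set $\{G_0=0\}$ has real codimension at least two, while $y$ has one. The lemma follows from Sard's theorem.
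\end{proof}

\subsection*{The extension}

\begin{prop}\label{local}
Let $f$ be a germ of solution at $0\in\C^n$. Suppose that the function
$$(t,v)\mapsto G\big(\Lambda(t)jf(t,0),v\big)$$
is not identically zero. Then $f$ has the property of Definition \ref{stable} for $i=1$, in the given coordinates.
\end{prop}

\begin{proof}
The function in the statement is meromorphic in $t$ and polynomial in $v$. So it has the form $t^p\big(G_0(v)+O(t)\big)$ with $p\in\Z$ and $G_0\neq0$. Choose $W$ as in Lemma \ref{theta}. If $c>0$ is small, $f$ is a solution near $\cD_{3c}^n$ and $G$ has no zeros on the compact set
$$\K=\big\{\big(\Lambda(t)jf(t,0),v(iy,0)\big)\colon|t|=c,\ y\in\R\big\}.$$
By \eqref{period}, the set $\K'=\{\lambda v(\zeta,0)\colon\zeta\in\C,\ |\lambda|=1\}$ is compact, and it is disjoint from $Z$. Fix $\kappa>0$ such that the closed $3\kappa$-neighborhoods of $\K$ and $\K'$ lie in $\{G\ne0\}$ and in $J\setminus Z$, respectively. Then fix $\delta<\min\{c/2,1/2\}$ such that, for $|\ell|\le\delta$,
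\begin{equation}\label{near}
\dist\big((\Lambda(t)jf(t,\ell),v(iy,\ell)),\K\big)<\kappa,\qquad \dist\big(v(\zeta,\ell),\K'\big)<\kappa
\end{equation}
for all $|t|=c$, $y\in\R$ and $\zeta\in\C$.

Let $N$ be a positive integer. The pullback of $e^{N\zeta}W(\zeta,\ell)$ by $(s,\ell)\mapsto(Ns,\ell)$ is $2\pi i$-periodic in $s$. So it is the pullback by $(s,\ell)\mapsto(ce^s,\ell)$ of a holomorphic tensor field $w_N$ on $\C^*\times\C^{n-1}$. With
$$t=ce^s,\qquad \zeta=Ns,\qquad a=\re\zeta=N\log\frac{|t|}{c},\qquad M=e^{N\zeta+a^2/2},$$
we have
\begin{equation}\label{wN}
\Lambda(t)\,jw_N(t,\ell)=M\,\Gamma_NU(N+a)\,v(\zeta,\ell),\qquad \log|M|=a\Big(N+\frac a2\Big).
\end{equation}
Write $w_N=w_N^++w_N^-$, where $w_N^-$ collects the negative powers of $t$ in the Laurent expansion. On the circle $|t|=c/e$ we have $|M|=e^{-N^2/2}$, so $w_N=O(N^{-\infty})$ there for $|\ell|\le1$. By Cauchy's estimates,
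\begin{equation}\label{minus}
jw_N^-=O(N^{-\infty})\quad\text{for }|t|\ge c/2,\ |\ell|\le\delta .
\end{equation}
Let $f_N$ be the Taylor polynomial of $f$ of degree $N$, and define the entire map
$$F_N=f_N+w_N^+ .$$
We have $jf_N\to jf$ uniformly on $\cD_{2c}^n$. Fix $R$ and consider the points with $|t|\le R$ and $|\ell|\le\delta$. There are three regions; the constants below may depend on $R$ but not on $N$.

\smallskip
\noindent\emph{The disc $a\le-N^{-1/2}$.} On its part $|t|\ge c/2$ we have $\log|M|\le-\sqrt N/2$. So $jw_N^+=O(N^{-\infty})$ there, by \eqref{wN} and \eqref{minus}. By the maximum principle this holds on the whole disc. Hence $jF_N-jf\to0$ uniformly in this region. This gives the lower bound for $\dist(jF_N,\Sigma)$ in the region, and also the convergence $F_N\to f$ on $\Delta_\delta^n$.

\smallskip
\noindent\emph{The annulus $|a|\le N^{-1/2}$.} Here
$$\Lambda(t)\,jF_N=x+M\,\Gamma_NU(N)v',\qquad x=\Lambda(t)\,j(f_N-w_N^-),\quad v'=U(a)v(\zeta,\ell).$$
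Since $a\to0$ and $|t|\to c$, it follows from \eqref{near} that $(x,v')$ is within $2\kappa$ of $\K$ for large $N$. Lemma \ref{lines} then applies to $(x+x',v')$ for every $|x'|\le\kappa$. Thus $\dist(\Lambda(t)jF_N,\Sigma)\ge\kappa$. As $\Lambda(t)$ is bounded and preserves $\Sigma$, we get the required bound.

\smallskip
\noindent\emph{The annulus $a\ge N^{-1/2}$.} Here $b=N+a$ lies between $N$ and a constant multiple of $N$, and $|M|\ge e^{\sqrt N}\ge b^{C_0}$ for large $N$. By \eqref{near} and Lemma \ref{cone}, we have $MU(b)v''\notin\Sigma$ whenever $|v''-v(\zeta,\ell)|\le\kappa$. The norms of $U(-b)$ and $\Gamma_N^{-1}\Lambda(t)$ are bounded by powers of $N$. Hence \eqref{wN} gives, for some constant $C$,
$$\dist(jw_N,\Sigma)\ge|M|\,N^{-C}.$$
If $|t|\le2c$, then $jf_N$ is bounded. If $|t|\ge2c$, then $|jf_N|\le e^{C'N}$ for some constant $C'$, while $|M|\ge2^{N^2}$. In both cases \eqref{minus} gives $\dist(jF_N,\Sigma)\ge1$ for large $N$.
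\end{proof}

The hypothesis of the proposition can be achieved at all points simultaneously.

\begin{lem}\label{generic}
Let $X$ be Stein, and let $C$ be a compact subset of a chart of $X$ over which a frame of $E$ is fixed. Let $f$ be a solution near $C$. There are arbitrarily small holomorphic sections $h$ of $\E$ on $X$ such that $f+h$ is stably extendable at every point of $C$.
\end{lem}

\begin{proof}
Fix $v_0$ with $G(\cdot,v_0)\ne0$ and set $g(t,x)=G(\Lambda(t)x,v_0)$. For each $t\neq0$ this is a nonzero polynomial in $x$. Choose a bounded neighborhood $O$ of $C$ and $\epsilon>0$ such that $f$ is a solution near $\overline O+\cD_\epsilon^n$. Choose distinct points $t_0,\dots,t_n\in\Delta_\epsilon\setminus\{0\}$.

By Cartan's Theorem B and compactness, there is a finite-dimensional space $\mathcal S$ of global sections whose $r$-jets at the points $z+t_0e_i,\dots,z+t_ne_i$ can be prescribed arbitrarily, for every $z\in\overline O$ and every $i$. Then
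$$O\times\mathcal S\to J^{n+1},\qquad(z,h)\mapsto\big(j(f+h)(z+t_ke_1)\big)_{0\le k\le n},$$
is a submersion. The preimage of $\prod_k\{g(t_k,\cdot)=0\}$ has codimension at least $n+1$, so its projection to $\mathcal S$ has measure zero. For small $h$ outside this projection, the germ of $f+h$ at every $z\in O$ satisfies the hypothesis of Proposition \ref{local}. The other directions are treated in the same way, after a permutation of the coordinates.
\end{proof}

\section{Extending solutions along totally real discs}

In this section $\Sigma$ is any closed invariant set. We corrugate a totally real disc in the imaginary directions, so that it becomes very long while staying close to itself. The idea comes from holonomic approximation \cite{EM}, but here no normal direction is needed. The last step is the Gaussian approximation used in \cite{MOW}.

\begin{prop}\label{handle}
Let $X$ be Stein and let $A\subset X$ be compact and $\mathcal O(X)$-convex. Let $D$ be a closed ball of $\R^k\subset\C^n$ in a chart, $0\le k\le n$. Suppose that $D\cap A=\partial D$ and that $A\cup D$ has a basis of Stein neighborhoods. Let $\sigma$ be a formal solution equal to $jf$ near $A$. Then there is a solution $F$ near $A\cup D$, arbitrarily close to $f$ near $A$, such that $jF$ is homotopic to $\sigma$ over $A\cup D$ through formal solutions that are arbitrarily close to $jf$ on $A$.
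\end{prop}

\begin{proof}
Fix a frame of $E$ near $D$. By the Oka--Weil theorem and a small change of $\sigma$, we can assume that $f$ is a holomorphic section on $X$ and that $\sigma$ is smooth on $D$. For $x\in D$ consider the polynomial $p_x=\sigma(x)-jf(x)\in J$. It vanishes for $x$ outside a compact subset $D_0$ of $D\setminus\partial D$. Set
$$H(x,z)=f(z)+p_x(z-x).$$
There is $\eta_0>0$ such that $jH(x,\cdot)(z)$ stays at a positive distance from $\Sigma$ for $x\in D$ and $|z-x|\le\eta_0$.

Write $z=(z',z'')\in\C^k\times\C^{n-k}$. We shall use maps of $(x,z'')$ that are smooth in $x\in\R^k$ and holomorphic in $z''$. Their Taylor series are regarded as formal power series with complex coefficients. In this way they have jets in $J$ and obey the chain rule.

Let $\theta_0\in(\pi/2,\pi)$ be the first zero of the Bessel function $J_0$. Then $e^{i\theta_0\cos y}$ has mean zero, so it has a periodic primitive $\xi(y)$. Moreover, $|1+\lambda\xi'|\ge\sin\theta_0$ for all $\lambda\ge0$. Take a smooth function $\chi\colon D\to[0,1]$ that equals $1$ near $D_0$ and $0$ near $\partial D$. Define $\Psi=\Psi^\eta$ by
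$$\Psi_j=x_j+\eta\,\chi(x)\,\xi(Nx_j)\quad(j\le k),\qquad\Psi_j=z_j\quad(j>k).$$
The matrix $d\Psi$ differs by $O(\eta)$ from a diagonal matrix whose entries have modulus at least $\sin\theta_0$. Fix $\eta>0$ so small that, for this and all smaller values and for all $N$, the matrix $d\Psi$ is invertible and $|\Psi(x)-x|\le\eta_0$. Put
$$g(x,z'')=\mu\big(d\Psi(x)\big)^{-1}H\big(x,\Psi(x,z'')\big).$$
We have $g=f$ for $x$ near $\partial D$. For $x\in D$, let $\Xi$ denote the first $k$ components of the formal inverse of $\Psi$ at $\Psi(x)$. Then
\begin{equation}\label{jg}
jg(x)=T_\Psi(x)\;j\big[H(\Xi(z),z)\big](\Psi(x)).
\end{equation}

Outside $D_0$ the map $H$ does not depend on its first argument. Near $D_0$, in the variable $y=Nx_j$ we have $\Psi_j=y/N+\eta\xi(y)$. For large $N$ the formal inverse of this function of $y$ has bounded derivatives. So the derivatives of $\Xi$ of orders $1,\dots,r$ are $O(1/N)$. In both cases the last factor of \eqref{jg} equals $jH(x,\cdot)(\Psi(x))+O(1/N)$. By invariance, $jg(x)\notin\Sigma$ on $D$ for large $N$. Removing the term $O(1/N)$ linearly and then decreasing $\eta$ to $0$, we obtain a homotopy of formal solutions from $jg$ to $\sigma$ over $D$, fixed near $\partial D$.

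It remains to make $g$ holomorphic. Let $u(x,z'')$ be the Taylor polynomial in $z''$, of degree $r$, of $g-f$. Its coefficients are supported in a compact set $D_1\subset D\setminus\partial D$. The entire maps
$$u_\epsilon(z)=(\pi\epsilon)^{-k/2}\int_{\R^k}u(x,z'')\exp\Big(-\frac1\epsilon\sum_{j\le k}(z_j-x_j)^2\Big)dx$$
satisfy $ju_\epsilon\to ju$ uniformly on $D$ as $\epsilon\to0$. They tend to zero locally uniformly on the open set $O=\{|\im z'|<\dist(\re z',D_1)\}$, which contains $\partial D$.

Take a cut-off function $\chi_1$ on $X$, equal to $1$ near $D$, with $A\cap\supp\chi_1\subset O$. On a small Stein neighborhood of $A\cup D$ we have $\bar\partial(\chi_1u_\epsilon)\to0$ in the $C^\infty$ topology. By the open mapping theorem, there are smooth sections $v_\epsilon\to0$ there with $\bar\partial v_\epsilon=\bar\partial(\chi_1u_\epsilon)$. For small $\epsilon$, the section $F=f+\chi_1u_\epsilon-v_\epsilon$ has the required properties.
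\end{proof}

\section{Proof of the results}

We say \emph{\'etale} for locally biholomorphic. Let $Y$ be a complex manifold of dimension $n$, \emph{not necessarily Hausdorff}. Let $K\subset L$ be compact sets in $\C^n$, and let $\varphi$ be an \'etale map from a neighborhood of $K$ to $Y$. We say that $\varphi$ \emph{extends approximately from $K$ to $L$} if, for every $\epsilon>0$, there is an \'etale map $\psi$ from a neighborhood of $L$ to $Y$ such that
$$\psi=\varphi\circ\gamma\ \text{ near }K,\qquad\text{with $\gamma$ holomorphic and }|\gamma-\id|<\epsilon\text{ on }K.$$
The following proposition is proved in Section \ref{last}.

\begin{prop}\label{etale}
Suppose that $Y$ is covered by open sets biholomorphic to the cross $\Cr(1)$, and let $K\subset\C^n$ be compact and convex. Then every \'etale map from a neighborhood of $K$ to $Y$ extends approximately from $K$ to every compact set $L\supset K$.
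\end{prop}

A \emph{Cartan pair} in $X$ is a pair $(A,B)$ of compact sets such that $A\cup B$ has a basis of Stein neighborhoods and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. We use the following result.

\begin{thm}[Splitting lemma, {\cite[Theorem 4.1]{F03}}]\label{split}
Let $(A,B)$ be a Cartan pair and let $O$ be a neighborhood of $A\cap B$. There are neighborhoods $A'\supset A$ and $B'\supset B$ with the following property. Every injective holomorphic map $\gamma\colon O\to X$ close enough to the identity can be written as $\gamma=\beta\circ\alpha^{-1}$ near $A\cap B$. Here $\alpha\colon A'\to X$ and $\beta\colon B'\to X$ are injective holomorphic maps that tend to the identity with $\gamma$.
\end{thm}

We also use Cartan's classical lemma, which is the same statement for holomorphic automorphisms of a vector bundle that are close to the identity; see \cite[Chapter 5]{F17}.

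A Cartan pair $(A,B)$ is a \emph{convex bump} if $B$ lies in a chart in which $B$ and $A\cap B$ are convex. We fix a frame of $E$ near $B$.

\begin{prop}\label{bump}
Let $\Sigma$ be a closed invariant set and let $(A,B)$ be a convex bump in a Stein manifold. Let $f$ be a solution near $A$ that is stably extendable at every point of $C=A\cap B\neq\emptyset$. Then $f$ is a uniform limit, near $A$, of solutions defined near $A\cup B$.
\end{prop}

\begin{proof}
Cover $C$ by finitely many open sets $P_a$, identified with polydiscs $\Delta_{\delta_a}^n$ by coordinates as in Definition \ref{stable}. We take them small enough to lie in the chart and in the domain of $f$. Let $O$ be their union. Let $Y$ be obtained from the disjoint union of $O$ and the crosses $\Cr(\delta_a)$ by identifying each $P_a$ with the central polydisc of $\Cr(\delta_a)$. This manifold, which need not be Hausdorff, is covered by the crosses. Denote by $\T_{a,i}\subset Y$ the $i$-th tube of the $a$-th cross. By construction,
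\begin{equation}\label{meet}
\T_{a,i}\cap O=P_a,\qquad\T_{a,i}\cap\T_{b,j}=P_a\cap P_b\quad\text{if }(a,i)\ne(b,j).
\end{equation}

Apply Proposition \ref{etale} to the inclusion $O\to Y$, from a convex neighborhood of $C$ to a neighborhood of $B$. We get an \'etale map $\psi$ to $Y$ that near $C$ is a map $\gamma$ into $O$, as close to the identity as we wish. By Theorem \ref{split} for the pair $(B,A)$, we have $\gamma\circ\beta=\alpha$ near $C$. Here $\alpha$ and $\beta$ are close to the identity near $A$ and near $B$, respectively. Thus
$$\Phi=\psi\circ\beta$$
is an \'etale map from a neighborhood of $B$ to $Y$, and $\Phi=\alpha$ near $C$.

Suppose first that there is no auxiliary bundle $E$. Then $\alpha^*f$ is a solution near $A$, arbitrarily close to $f$. From now on $\alpha$ and $\Phi$ are fixed. Choose open neighborhoods $A'$ and $B'$ of $A$ and $B$, relatively compact in the domains of $\alpha^*f$ and $\Phi$, such that $\Omega=A'\cup B'$ is Stein and $\Phi=\alpha$ maps $A'\cap B'$ into $O$. By compactness there is $R$ such that $\Phi(B')$ meets each tube only in its part $\T_i(\delta_a)\cap\Delta_R^n$. Let $F_{a,i,N}$ be the maps given by Definition \ref{stable} for this $R$. Consider the following open cover of $\Omega$, with a section on each of its members:
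$$\alpha^*f\ \text{ on }A',\qquad\Phi^*F_{a,i,N}\ \text{ on }B'\cap\Phi^{-1}(\T_{a,i}).$$

By \eqref{meet}, on the intersection of two distinct members both sections converge locally uniformly to $\Phi^*f$. So their differences form a cocycle that tends to zero as $N\to\infty$. Since $H^1(\Omega,\E)=0$, the coboundary map from $0$-cochains to $1$-cocycles of this cover is a continuous surjection of Fr\'echet spaces. By the open mapping theorem, we can add to our sections holomorphic corrections that tend to zero and obtain a section $F_N$ on $\Omega$.

Write $A\cup B$ as a union of compact sets, one in each member of the cover. On each of them, the jets of the uncorrected section keep a distance from $\Sigma$ that is bounded below independently of $N$. This is because $\Phi$ is fixed and $T_\Phi$ preserves $\Sigma$. Hence $F_N$ is a solution near $A\cup B$ for large $N$, and $F_N\to\alpha^*f$ near $A$.

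In the presence of $E$, write $E$ as a direct summand of a trivial bundle. The projection onto $E$ gives an isomorphism $\alpha^*E\to E$ near $A$. It turns $\alpha^*f$ into a solution $f_A$ close to $f$. Near $C$, in the fixed frame, we have $f_A=g\,\alpha^*f$ for a matrix $g$ that tends to the identity with $\alpha$. By Cartan's lemma, $g=g_A^{-1}g_B$, where $g_A$ and $g_B$ are automorphisms of $E$ close to the identity near $A$ and near $B$. The previous argument now applies to the sections $g_Af_A$ and $g_B\Phi^*F_{a,i,N}$.
\end{proof}

\subsection*{Proof of Theorems \ref{main} and \ref{criterion}}
Under the hypotheses of either theorem, if $(A,B)$ is a convex bump, every solution near $A$ can be approximated by solutions near $A\cup B$. For Theorem \ref{criterion} this is Proposition \ref{bump}. For Theorem \ref{main} we first perturb the solution by Lemma \ref{generic}.

Choose a strongly plurisubharmonic Morse exhaustion $\rho$ of $X$, with $0$ as a regular value, such that $K\subset\{\rho<0\}$ and $\sigma=jf$ near $\{\rho\le0\}$. We can assume that each level has at most one critical point, and that $\rho$ is in quadratic normal form there. We use two geometric facts from \cite[Section 6]{F03}; see also \cite[Section 4]{F04}.
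\begin{itemize}
\item[(a)] If a strongly plurisubharmonic function with compact sublevel sets has no critical values in $[a,b]$, its sublevel set at $b$ is obtained from the one at $a$ by attaching finitely many convex bumps.
\item[(b)] Let $c_0$ be a critical value of $\rho$. There are $c_-<c<c_0<c_+$, arbitrarily close to $c_0$, such that $A=\{\rho\le c\}$ and the descending disc $D$ of the critical point are as in Proposition \ref{handle}. Moreover, every neighborhood of $A\cup D$ contains a sublevel set of another strongly plurisubharmonic function, which contains $\{\rho\le c_-\}$. From this set one reaches a sublevel set containing $\{\rho\le c_+\}$ without crossing critical values.
\end{itemize}

Suppose that the formal solution is the jet of a solution near the smaller set in (a). We approximate this solution by a solution $F$ near the larger set. The smaller set is a strong deformation retract of the larger one, and $J^r\E\setminus\Sigma(\E)$ is a fiber bundle over $X$. So the short linear homotopy to $jF$ over the smaller set extends to a homotopy of formal solutions on $X$ that ends at $jF$ near the larger set. At a critical value we use Proposition \ref{handle}, followed by (b) and (a).

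We obtain an exhaustion by compact sets $K\subset K_1\subset K_2\subset\cdots$ and formal solutions $\sigma_1=\sigma,\sigma_2,\dots$, with $\sigma_\nu=jf_\nu$ near $K_\nu$. There is a homotopy from $\sigma_\nu$ to $\sigma_{\nu+1}$ that is as small as we wish on $K_\nu$. Choose these sizes summable, and so small that the total change on $K_\nu$ after the $\nu$-th step is less than half the distance from $\sigma_\nu(K_\nu)$ to $\Sigma(\E)$. Then $f_\nu$ converges to a solution $F$ on $X$, as close to $f$ on $K$ as we wish. The concatenation of the homotopies joins $\sigma$ to $jF$. \qed

\subsection*{Proof of Theorem \ref{growth}}
The formal distribution has an underlying topological subbundle of $TX$. By the Oka--Grauert principle it is isomorphic to the dual $E^*$ of a holomorphic bundle $E$. We take $\E=TX\otimes E$ and $r=s-1$. A section of $\E$ is a bundle map $E^*\to TX$, given locally by vector fields $X_1,\dots,X_k$.

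Let $\Omega_j\subset J$ be the Zariski open set on which, for all $i\le j$, the brackets of length at most $i$ span a space of dimension $\min\{n_i,n\}$ at the origin. Put $\Sigma=J\setminus\Omega_s$. This set is invariant under changes of coordinates and of frame. The image of a solution is a distribution of maximal growth. The jets of bundle maps with a given injective value and a given jet of the image form an affine space, so the formal distribution lifts to a formal solution. By Theorem \ref{main}, it suffices to show that $\Sigma$ has codimension at least two.

The set $J\setminus\Omega_1$ has codimension $n-k+1\geq2$. Let $2\le j\le s$ and take a point of $\Omega_{j-1}$. For a word $I=(i_1,\dots,i_p)$ write $X_I=X_{i_1}\cdots X_{i_p}$. We claim that the functionals $\phi\mapsto X_I\phi(0)$, $|I|\le j-1$, are linearly independent; compare \cite{HM}. Indeed, take a homogeneous basis of the free Lie algebra. By the Poincar\'e--Birkhoff--Witt theorem, the words can be replaced by the ordered monomials in this basis of total length at most $j-1$. The principal symbols of these operators at $0$ are distinct monomials in linearly independent vectors, which proves the claim.

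Thus, given numbers $c_I$ for $|I|=j$, there are polynomials $\phi_1,\dots,\phi_k$ such that
$$X_I\phi_i(0)=0\ \text{ if }|I|<j-1,\qquad X_I\phi_i(0)=c_{(I,i)}\ \text{ if }|I|=j-1 .$$
Let $u$ be a constant vector and replace $X_i$ by $X_i+\epsilon\phi_iu$. Apply the brackets to the coordinate functions and use the Leibniz rule. To first order in $\epsilon$, the values at $0$ of the brackets of length less than $j$ do not change, while the value of a Lie polynomial $\sum_{|I|=j}b_IX_I$ changes by $\epsilon\big(\sum b_Ic_I\big)u$.

So the values of the $n_j-n_{j-1}$ basic brackets of length $j$, taken modulo the shorter ones, define locally a submersion from $\Omega_{j-1}$ to the space of $(n_j-n_{j-1})\times(n-n_{j-1})$ matrices. The set $\Omega_{j-1}\setminus\Omega_j$ is the preimage of the matrices of non-maximal rank. Its codimension is therefore $|n-n_j|+1\ge2$. \qed

\subsection*{Proof of Corollary \ref{corengel}}
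An Engel structure $\D$ contains a line bundle $W$, the kernel of the bracket pairing $\D\otimes(\D^2/\D)\to TX/\D^2$. With $L=\D/W$, the brackets give $\D^2/\D\simeq W\otimes L$ and $TX/\D^2\simeq W\otimes L^2$. Hence, topologically,
\begin{equation}\label{splitting}
TX\simeq L\oplus W\oplus(W\otimes L)\oplus(W\otimes L^2).
\end{equation}
This gives the stated Chern classes, with $w=c_1(W)$ and $l=c_1(L)$.

Conversely, $X$ has the homotopy type of a CW complex of dimension at most four. On such a complex, a complex bundle of rank four is determined by $c_1$ and $c_2$. So \eqref{splitting} holds for the line bundles with classes $w$ and $l$. The distribution \eqref{engel} is preserved by the linear maps
$$(x_1,x_2,z_1,z_2)\mapsto(bx_1,ax_2,abz_1,ab^2z_2),\qquad a,b\in\C^*.$$
Therefore \eqref{splitting} defines an Engel structure on each vector space $T_xX$, depending continuously on $x$. Choose continuously the $3$-jet of a biholomorphism $(T_xX,0)\to(X,x)$ tangent to the identity; this is possible because such jets form a contractible space. We obtain a formal Engel structure, and Theorem \ref{growth} applies. \qed

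\subsection*{Proof of Corollary \ref{corsep}}
The equation $dz=\omega$ defines a contact structure exactly when $d\omega$ is nondegenerate. So (1) implies (2), and (2) clearly implies (3).

Assume (3). Take $\E=T^*X$ and $r=1$, and let $\Sigma$ be the set of jets with degenerate exterior differential. The $1$-jets with value zero form the bundle $T^*X\otimes T^*X$, so (3) gives a formal solution. By Darboux's theorem, a germ of solution is $\sum x_idy_i+dh$ in suitable coordinates. Replacing $h$ by its Taylor polynomials gives entire forms with the same constant differential, so their jets keep a fixed distance from $\Sigma$. Thus every germ is stably extendable, and Theorem \ref{criterion} gives (1). \qed

\section{Final remarks}

The assumption on the codimension in Theorem \ref{main} cannot be dropped.

\begin{example}\label{picard}
Take $V=\C$ with the trivial representation, $r=0$ and $\Sigma=\{0,1\}$. By Picard's theorem every solution on $\C^n$ is constant, so approximation fails.
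\end{example}

\begin{rem}
Theorem \ref{main} also applies to singularities of maps. For instance, the $2$-jets of maps $\C^n\to\C^n$ that are singular and are not folds form a proper algebraic subset of the irreducible hypersurface $\{\det=0\}$. So the h-principle with approximation holds for holomorphic maps $X\to\C^n$ whose only singularities are folds.
\end{rem}

\begin{rem}
It is asked in \cite{FR} whether the variables of a distribution can always be separated at a generic point. If $k(n-k)>n$, the usual count of parameters shows that they cannot. The $r$-jets of $k$ vector fields form a space of dimension $kn\,r^n/n!+O(r^{n-1})$. Those that span a distribution with separated variables in some coordinates depend on a change of coordinates, a change of frame and functions of $k<n$ variables. So they lie in an invariant algebraic set of dimension at most $(n+k^2)r^n/n!+O(r^{n-1})$. For large $r$ its codimension exceeds $n$, so a generic formal solution avoids it and we can add it to $\Sigma$. In this range, the distribution of Theorem \ref{growth} can therefore be chosen so that the variables separate at no point.
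\end{rem}

We have not proved parametric versions of our theorems. Also, Theorem \ref{main} says nothing about maximal growth in the dimensions $n=n_j$, where $\Sigma$ is a hypersurface. The first such case without a local normal form is that of Cartan's distributions.

\medskip
\noindent\textbf{Question:} Does Theorem \ref{growth} hold for $k=2$ and $n=5$?

\section{Proof of Proposition \ref{etale}}\label{last}

We first treat germs, then polydiscs, and finally convex sets. The main tool is a noncritical function of one variable that sends long rays close to their initial points, like the functions $\int e^{-t^m}dt$ of Nevanlinna theory. It is obtained from Mergelyan's theorem, as in \cite[Theorem 3.1]{F03}. The removal of one face of a polyhedron at a time is borrowed from \cite{F03,Kus}. All \'etale maps denoted by $\varphi$ or $\psi$ take values in $Y$.

Let $P\subset\C$ be a compact convex set with $0$ in its interior. For $t\in\C$, let $m_P(t)$ be the largest number in $(0,1]$ such that $m_P(t)\,t\in P$.

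\begin{lem}\label{plane}
Let $P\subset\Delta_R$ and $\eta>0$. There are entire functions $\pi$ and $m$, with $\pi'$ and $m$ nowhere zero, and a Cartan pair $(A,B)$ with $A\cup B=\cD_R$, such that:
\begin{enumerate}
\item $P\subset A\setminus B$, and $P\cup B$ has connected complement;
\item $|\pi(t)-m_P(t)t|<\eta$ and $|m(t)-m_P(t)|<\eta$ on $A$;
\item $B$ is a finite disjoint union of compact sets $B_j$, and $t\mapsto m_P(t)t$ maps each $B_j$ into an arc of $\partial P$ of diameter less than $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Take finitely many radii of $\cD_R$ that cut $\partial P$ into arcs of diameter less than $\eta$. Let $S$ be the union of $P$ and these radii. Let $h$ be a continuous function on $S$ that vanishes on $P$ and, along each radius, falls very quickly to a large negative value after leaving $P$. By Mergelyan's theorem, $h$ and $\log m_P$ are approximated uniformly on $S$ by polynomials $p$ and $q$. Then $\pi=\int_0^te^{p}$ and $m=e^q$ satisfy the inequalities in (2) on $S$. For small $\kappa>0$, the sets
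$$A=\{t\in\cD_R\colon\dist(t,S)\le2\kappa\},\qquad B=\{t\in\cD_R\colon\dist(t,S)\ge\kappa\}$$
have the stated properties. The sets $B_j$ are the parts of $B$ between consecutive radii.
\end{proof}

\begin{lem}\label{glue}
Let $\varphi$ be \'etale on an open set of $\C^n$, and let $\Theta\colon\C^n\to\C^n$ be \'etale. Let $(L_0,L')$ be a Cartan pair in $\C^n$ with union $L$ and intersection $C$, where $L'$ is a disjoint union of compact sets $L_1,\dots,L_p$. Suppose that, for $j=0,\dots,p$, the map $\varphi$ extends approximately from a compact set $K_j$ to a compact set $M_j$, and that
$$\Theta(L_j)\subset\operatorname{int}M_j,\qquad\Theta(L_j\cap C)\subset\operatorname{int}K_j .$$
If $K\subset L_0$ is compact and $\Theta(K)\subset\operatorname{int}K_0$, then $\varphi\circ\Theta$ extends approximately from $K$ to $L$.
\end{lem}

\begin{proof}
Compose the approximate extensions with $\Theta$. We get \'etale maps $\psi_0$ and $\psi'$ on fixed neighborhoods of $L_0$ and $L'$. Since $\Theta$ is \'etale, maps close to the identity lift through $\Theta$ near any compact set. So
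$$\psi_0=\varphi\circ\Theta\circ\gamma_0\ \text{ near }C\cup K,\qquad\psi'=\varphi\circ\Theta\circ\gamma'\ \text{ near }C,$$
where $\gamma_0$ and $\gamma'$ are arbitrarily close to the identity on fixed neighborhoods. By Theorem \ref{split}, we have $(\gamma')^{-1}\circ\gamma_0=\beta\circ\alpha^{-1}$ near $C$. Then $\psi_0\circ\alpha$ and $\psi'\circ\beta$ agree near $C$ and define an \'etale map near $L$. Near $K$ it equals $\varphi\circ\Theta\circ\gamma_0\circ\alpha$.
\end{proof}

In each application, $\Theta$ can be taken arbitrarily close to the identity on $K$. It then follows that $\varphi$ itself extends approximately from $K$ to $L$.

Let $Q=Q_1\times\dots\times Q_n$, where each factor is a closed disc or a point. An \'etale map $\varphi$ near $Q$ is \emph{$i$-extendable at $Q$} if there is a closed polydisc $Q^+$, with $Q$ in its interior, such that $\varphi$ extends approximately from $Q^+$ to $Q^++\cD_Re_i$ for every $R$. Any smaller such polydisc then has the same property.

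\begin{lem}\label{germs}
Every \'etale map is $i$-extendable at each point of its domain, for every $i$.
\end{lem}

\begin{proof}
We begin with a special case. Let $\gamma$ be an \'etale map from a neighborhood of $\cD_\delta^n$ to $\C^n$ that changes only the $i$-th coordinate, and let $R>\delta$. We claim that $\gamma$ is a uniform limit on $\cD_\delta^n$ of \'etale maps $\Phi\colon\C^n\to\C^n$ such that
\begin{equation}\label{crosses}
\Phi\big(\overline{\Cr(\delta)}\cap\cD_R^n\big)\subset\Cr(2\delta).
\end{equation}
Let $z'$ denote the coordinates other than $z_i$. The $i$-th component of $\gamma$ has the form $g(z')+\int_0^{z_i}e^{h(z',u)}du$, and by approximation we can assume that $g$ and $h$ are polynomials. Apply Lemma \ref{plane} with $P=\cD_\delta$ and a small $\eta<\delta$. By Runge's theorem there is a polynomial $\chi$ very close to $1$ on $P$ and to $0$ on $B$. Put $\lambda(z')=\prod_{j\ne i}\chi(z_j)$ and
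$$\Phi_j(z)=\pi(z_j)\quad(j\ne i),\qquad\Phi_i(z)=\lambda(z')g(z')+\int_0^{z_i}e^{\lambda(z')h(z',u)}du .$$
This map is \'etale, and it is close to $\gamma$ on $\cD_\delta^n$.

To check \eqref{crosses}, let $z\in\overline{\Cr(\delta)}\cap\cD_R^n$. If $z_j\in A$ for all $j\ne i$, then $|\Phi_j(z)|<2\delta$ for all $j\ne i$. Otherwise $z_j\in B$ for some $j\ne i$, and all the other coordinates lie in $P$. Then $\lambda(z')$ is very small, so $\Phi_i(z)$ is close to $z_i$. Hence all the components of $\Phi(z)$ other than the $j$-th have modulus less than $2\delta$. The claim is proved.

Now let $\varphi$ be an \'etale germ at $0$. By the hypothesis on $Y$, we can regard it as a germ with values in $\Cr(1)$. We can assume that $p=\varphi(0)$ satisfies $|p_j|<1$ for $j<n$. After a permutation of the source coordinates, the leading principal minors of $d\varphi(0)$ are nonzero. Then
$$\varphi=\tau\circ\gamma_n\circ\dots\circ\gamma_1,$$
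where $\tau$ is the translation by $(p_1,\dots,p_{n-1},0)$, each $\gamma_i$ is an \'etale germ at $0$ that changes only the $i$-th coordinate, and $\gamma_i(0)=0$ for $i<n$.

Choose $\delta$ so small that the $\gamma_i$ are \'etale near $\cD^n_{2^n\delta}$ and $\tau(\Cr(2^n\delta))\subset\Cr(1)$. Apply the claim successively to each $\gamma_i$, with $2^{i-1}\delta$ in place of $\delta$ and with a radius large enough to contain the previous image. The composition of the resulting maps with $\tau$ sends a neighborhood of $\overline{\Cr(\delta)}\cap\cD_R^n$ into $\Cr(1)\subset Y$. It is arbitrarily close to $\varphi$ on a fixed neighborhood of $0$. Since $\varphi$ is invertible there, this proves the lemma.
\end{proof}

\begin{lem}\label{polydiscs}
Every \'etale map near a product $Q$ of closed discs and points is $i$-extendable at $Q$, for every $i$.
\end{lem}

\begin{proof}
We use induction on the number $k$ of indices $j\ne i$ such that $Q_j$ is a disc. We can assume that $i=1$ and that $Q$ is centered at the origin.

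\smallskip
\noindent\emph{First case: $Q_1$ is a point.} For $k=0$ this is Lemma \ref{germs}. Let $k\ge1$ and write $Q=\{0\}\times Q_2\times Q'$, where $Q_2$ is a disc. By the inductive hypothesis, $\varphi$ is $2$-extendable at $Q$ and $1$-extendable at $\{0\}\times\{0\}\times Q'$. We can take the corresponding polydiscs of the form
$$K_0=\cD_{2\delta}\times Q_2^+\times Q'^+,\qquad K_1=\cD_{2\delta}\times\cD_{2\delta}\times Q'^+,$$
with $K_1\subset K_0$. Choose a closed polydisc $Q^\circ$ in the interior of $Q_2^+\times Q'^+$ that has $Q_2\times Q'$ in its interior.

Given $R>\delta$, apply Lemma \ref{plane} with $P=\cD_\delta$ and a small $\eta<\delta$. By Runge's theorem there is a polynomial $q$ such that $e^q$ is very close to $1$ on $P$ and very small on $B$. Set
$$\Theta(z)=\big(\pi(z_1),\,e^{q(z_1)}z_2,\,z_3,\dots,z_n\big),\qquad L_0=A\times Q^\circ,\qquad L_1=B\times Q^\circ .$$
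Then $\Theta(L_0)$ lies in the interior of $K_0+\C e_2$, and $\Theta(L_1)$ lies in the interior of $K_1+\C e_1$. Also, $\Theta(L_0\cap L_1)$ lies in the interior of $K_1$, and $\Theta$ is close to the identity on $P\times Q^\circ$. By Lemma \ref{glue}, $\varphi$ extends approximately from $P\times Q^\circ$ to $\cD_R\times Q^\circ$.

\smallskip
\noindent\emph{Second case: $Q_1$ is a disc.} Write $Q=Q_1\times Q'$. Choose a concentric closed disc $P$, slightly larger than $Q_1$, such that $\varphi$ is \'etale near $P\times Q'$. By the first case, $\varphi$ is $1$-extendable at $\{c\}\times Q'$ for each $c\in\partial P$. Let $D_c\times Q'_c$ be the corresponding polydiscs, and keep finitely many of them such that the interiors of the $D_c$ cover $\partial P$. Choose a closed polydisc $Q^\circ$ that has $Q'$ in its interior and lies in the interiors of these $Q'_c$, with $P\times Q^\circ$ in the domain of $\varphi$.

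Apply Lemma \ref{plane} and set
$$\Theta(z)=(\pi(z_1),z_2,\dots,z_n),\qquad L_0=A\times Q^\circ,\qquad L_j=B_j\times Q^\circ .$$
For small $\eta$, the set $\Theta(L_0)$ lies in the domain of $\varphi$, so we take for $K_0=M_0$ a compact neighborhood of it in that domain. Each set $\pi(A\cap B_j)$ is within $2\eta$ of a point of $\partial P$, so it lies in the interior of some $D_c$. We take $K_j=D_c\times Q'_c$. By Lemma \ref{glue}, $\varphi$ extends approximately from $P\times Q^\circ$ to $\cD_R\times Q^\circ$.
\end{proof}

\noindent\emph{End of the proof of Proposition \ref{etale}.}
We prove by induction on $k$ that the proposition holds for the sets $D\times Q$, where $D\subset\C^k$ is compact and convex and $Q\subset\C^{n-k}$ is a closed polydisc. The case $k=n$ is the proposition. For $k=0$ we apply Lemma \ref{polydiscs} in each of the $n$ directions, each time to the map obtained in the previous step.

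Let $k\ge1$. Enlarging $D$ slightly, we can assume that it has interior points and is the intersection of an arbitrarily large cube with finitely many half-spaces. It suffices to remove these half-spaces one at a time. Indeed, at the end we have an \'etale map near a polydisc containing $D\times Q$, and the case $k=0$ applies. So, in suitable affine coordinates, we must extend $\varphi$ approximately from
$$K=L\cap\{\re z_1\le1\}\qquad\text{to}\qquad L=D^+\times Q,$$
where $D^+\subset\C^k$ is compact and convex and $0\in K$.

Let $P$ be the intersection of $\{\re t\le1\}$ with a closed disc, centered at $0$, that contains the projection of $L$ to the first axis. By convexity, $z\mapsto m_P(z_1)z$ maps $L$ into $K$. For each $c\in\partial P$, the slice $K\cap\{z_1=c\}$ lies in the interior of a compact set $K_c$ in the domain of $\varphi$ that is the product of a disc, a convex set in $\C^{k-1}$ and a polydisc. By the inductive hypothesis, $\varphi$ extends approximately from $K_c$ to every larger compact set. The interior of $K_c$ also contains the slices over all points close to $c$.

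Apply Lemma \ref{plane} and set
$$\Theta(z)=\big(\pi(z_1),\,m(z_1)z_2,\dots,m(z_1)z_n\big),\quad L_0=L\cap\{z_1\in A\},\quad L_j=L\cap\{z_1\in B_j\}.$$
On $L_0$ we have $\Theta(z)=m_P(z_1)z+O(\eta)$. So, for small $\eta$, the set $\Theta(L_0)$ lies in the domain of $\varphi$, and $\Theta$ is close to the identity on $K$. The set $\Theta(L_0\cap L_j)$ is within $O(\eta)$ of the part of $K$ over an arc of $\partial P$ of diameter less than $\eta$. By compactness of $\partial P$, for small $\eta$ each of these sets lies in the interior of some $K_c$. Lemma \ref{glue} now shows that $\varphi$ extends approximately from $K$ to $L$. \qed

\end{document}
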